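\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fo}{\mathcal{F}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[The second level of the Delsarte hierarchy]{The exponential gap between the first two levels of the Delsarte hierarchy for binary linear codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_1(n,d)$ be the value of Delsarte's linear program for binary codes of length $n$ and distance $d$. Let $L_2(n,d)$ be the bound for linear codes given by the second level of the partial Fourier hierarchy of Loyfer and Linial, with the total mass as objective. We prove that $L_2(n,d)$ is exponentially smaller than $L_1(n,d)$ when $d/n$ lies in an interval around $\frac12-\frac1\pi$. Thus a fixed level of the hierarchy is asymptotically stronger than Delsarte's program. In particular, long binary linear codes of rate $\frac12$ have relative distance bounded away from $\frac12-\frac1\pi$, which is the exact limit of Delsarte's method.
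\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The rate-versus-distance problem is as old as coding theory. It asks how fast the largest size of a binary code of length $n$ and minimum distance $d\approx\delta n$ grows with $n$. The best lower bound on the exponent is still the one found by Gilbert and Varshamov in the 1950s. The best upper bounds come from the linear program introduced by Delsarte in 1973, see \cite{Del73}, whose value we denote by $L_1(n,d)$. In 1977 McEliece, Rodemich, Rumsey and Welch \cite{MRRW77} constructed dual solutions of this program, and their exponents stood for almost fifty years.

They were improved in 2026, see \cite{Ope26,GJL26}. Salmon then proved that $L_1(n,d)$ has rate $\frac12$ exactly at the relative distance
\[
\delta_*=\frac12-\frac1\pi=0.18169\ldots\,,
\]
see \cite{Sal26a}, and he determined the rate of $L_1$ at all distances in \cite{Sal26b}. Consequently, any further progress requires constraints that Delsarte's program does not contain.

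For linear codes, such constraints were proposed by Coregliano, Jeronimo and Jones \cite{CJJ22} and by Loyfer and Linial \cite{LL23}. At level $\ell$ of their hierarchies the unknown is a function of $\ell$ words, which stands for the indicator of $C^\ell$. Loyfer and Linial require all its partial Fourier transforms to be non-negative. Level one is Delsarte's program, and level $n$ gives the true size of an optimal linear code, see \cite{CJJLL25}. Level two already improves on level one numerically for small $n$. The problem that motivated these hierarchies is whether a fixed level also improves the exponent. Better asymptotic bounds are the stated main goal of \cite{LL23}. Dual solutions at every fixed level were constructed in \cite{CJJLL25}, but they only match bounds known from level one.

We show that level two does improve the exponent. Let $L_2(n,d)$ be the level-two bound of the partial Fourier hierarchy, with the objective function of \cite{CJJ22,CJJLL25}. We prove that there is a constant $\eta>0$ such that, for all large $n$,
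\begin{equation}\label{main}
L_2(n,d)\leq 2^{-\eta n}L_1(n,d)\qquad\big(|d/n-\delta_*|\leq\eta\big)\,.
\end{equation}
See Theorem \ref{thm:main} and Corollary \ref{cor:gap}. On this interval the rate of binary linear codes is therefore strictly below every bound that Delsarte's program can give. To our knowledge, this was not known at any relative distance.

The proof compares two facts about the weight enumerator near the point $z=i$.
\begin{enumerate}
\item A solution of Delsarte's program with rate $\frac12$ and distance $\delta_*$ must oscillate. It correlates with the functions $e^{i\theta|x|}$ for frequencies $\theta$ close to, but different from, $\frac\pi2$.
\item The level-two constraints allow such a correlation at $\theta=\frac\pi2$, where doubly even codes have it, but not at nearby frequencies.
\end{enumerate}
We obtain (1) by deforming the contour in Cauchy's formula for a positive definite test function. Away from two short arcs, the whole contribution of the contour becomes exponentially small. We obtain (2) by taking the partial Fourier transform of a function of $(x,y)$ with $x+y$ held fixed.

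Several ingredients have earlier sources. We learned from the work on the Cohn--Elkies program in \cite{Ope26} that a maximum principle between the two sides of the Fourier transform can locate the limit of a linear program. The threshold $\delta_*$ is Salmon's. We derive it again because we need estimates for all feasible points, in the spirit of the bounds on distance distributions in \cite{ABL01}. The test functions come from a theorem of Bergweiler and Eremenko \cite{BE15}. The identity behind (2) is a MacWilliams identity for joint weight enumerators \cite{MMS72}, and weights modulo $4$ were used by Brouwer \cite{Bro93} to strengthen Delsarte's program for linear codes of small length.

Section \ref{sec:programs} defines the two programs and the potentials that produce our test functions. Section \ref{sec:threshold} bounds the feasible points of Delsarte's program at distance $\delta_*$. Fact (2) is proved in section \ref{sec:linearity} and fact (1) in section \ref{sec:test}. They are combined in section \ref{sec:gap}. Appendix \ref{app:positive} contains what we need on polynomials with positive coefficients, and Appendix \ref{app:lower} contains the lower bound for $L_1$.

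\section{The linear programs}\label{sec:programs}

\subsection{The first two levels}
Let $|x|$ denote the Hamming weight of $x\in\F_2^n$. For functions on $\F_2^n$, and likewise on $\F_2^n\times\F_2^n$, set
\[
\widehat g(\xi)=\sum_x(-1)^{x\cdot\xi}g(x)\,,\qquad \inner{g}{T}=\sum_x g(x)T(x)\,.
\]
Let $\D(n,d)$ be the cone of functions $g$ on $\F_2^n$ such that $g\geq0$, $\widehat g\geq0$, and $g(x)=0$ for $0<|x|<d$. Every such function satisfies $g\leq g(0)$. Delsarte's bound is
\[
L_1(n,d)=\max\Big\{\sum_x g(x);\ g\in\D(n,d),\ g(0)=1\Big\}\,.
\]
If $n'\leq n$, then the restriction $g'$ of $g\in\D(n,d)$ to $\F_2^{n'}\times\{0\}$ belongs to $\D(n',d)$, because
\begin{equation}\label{shortening}
\widehat{g'}(\xi')=2^{n'-n}\sum_{\xi''}\widehat g(\xi',\xi'')\,.
\end{equation}

For a function $f$ on $\F_2^n\times\F_2^n$, let $\fo_1f$ denote its Fourier transform in the first variable. We call $f$ \emph{feasible} if
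\begin{enumerate}
\item $f(0,0)=1$, and $f(x,y)=0$ for $0<|x|<d$;
\item $f(x,y)=f(y,x)=f(x,x+y)$;
\item $f\geq0$, $\fo_1f\geq0$ and $\widehat f\geq0$.
\end{enumerate}
These are the constraints of \cite{LL23} at level two. Set
\[
L_2(n,d)=\max\Big\{\Big(\sum_{x,y}f(x,y)\Big)^{1/2};\ f\text{ feasible}\Big\}\,.
\]
If $C$ is a linear code of minimum distance at least $d$, then the indicator of $C\times C$ is feasible. Hence $|C|\leq L_2(n,d)$.

\begin{lem}\label{lem:slices}
Let $f$ be feasible. Then $f(\cdot,y)\in\D(n,d)$ for every $y$. If $\widehat T\geq0$, then the function $y\mapsto\inner{f(\cdot,y)}{T}$ belongs to $\D(n,d)$. In particular, $\fo_1f(\xi,\cdot)\in\D(n,d)$ for every $\xi$.
\end{lem}
\begin{proof}
The first claim is part of the definition. The second function equals $2^{-n}\sum_\xi\widehat T(\xi)\fo_1f(\xi,\cdot)$, and its Fourier transform equals $2^{-n}\sum_\xi\widehat T(\xi)\widehat f(\xi,\cdot)$. Both are non-negative. The function vanishes for $0<|y|<d$ by the symmetry of $f$. For the last claim, let $T$ be a character.
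\end{proof}

\subsection{Radial functions and admissible potentials}
Throughout the paper, the complex variables $z$ and $w$ are related by the involution
\[
w=\frac{1-z}{1+z}\,.
\]
It maps the unit disc onto the right half-plane and the segment $[-1,1]$ onto $[0,\infty]$.

Let $M_j(g)$ be the mean value of $g$ on the words of weight $j$. For a radial function $T$ on $\F_2^n$, set
\[
T_j=\sum_{|x|=j}T(x)\,,\qquad T^\sharp_j=2^{-n}\sum_{|\xi|=j}\widehat T(\xi)\,.
\]
Parseval's identity gives
\begin{gather}
P_T(z):=\sum_jT_jz^j=(1+z)^n\sum_jT_j^\sharp w^j\,,\notag\\
\inner gT=\sum_jM_j(g)\,T_j=\sum_jM_j(\widehat g)\,T^\sharp_j\,.\label{pairing}
\end{gather}

For $\Psi:\C\to\R$, define
\[
\Psi^\sharp(w)=\Psi(z)-\log|1+z|\,,\qquad
\Psi^*(\alpha)=\inf_{r>0}\big(\Psi^\sharp(r)-\alpha\log r\big)\quad(0\leq\alpha\leq1)\,.
\]
We call $\Psi$ a \emph{potential} if it is continuous, subharmonic and invariant under complex conjugation, and if $\Psi(z)-m\log|z|$ has a finite limit at infinity for some $m\leq1$. A potential is \emph{admissible} if $\Psi^\sharp(w)\leq\Psi^\sharp(|w|)$ for all $w$. The next lemma is proved in Appendix \ref{app:positive}. For the standard facts on subharmonic functions used below, see \cite{Ran95}.

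\begin{lem}\label{lem:BE}
Let $\Psi$ be admissible. Then $z\mapsto\Psi(sz)$ is admissible for $0<s<1$. Moreover, for each $n$ there is a real radial function $T$ on $\F_2^n$ with $\widehat T\geq0$ such that, as $n\to\infty$,
\begin{align}
\log|P_T(z)|&\leq n\Psi(z)+o(n)&&\text{locally uniformly in $z\in\C$}\,,\label{BE1}\\
\log T_j^\sharp&=n\Psi^*(j/n)+o(n)&&\text{uniformly in $0\leq j\leq n$}\,.\label{BE2}
\end{align}
\end{lem}

We say that such a function $T$ is \emph{attached} to $\Psi$.

\section{Delsarte's program at the threshold}\label{sec:threshold}

\subsection{The extremal potential}
Set $c=\frac12\log2$. For $\Re z>0$, let $X=2z/(1+z^2)$ and
\begin{equation}\label{beta}
\beta(z)=\frac2\pi\int_0^\infty\frac{d\tau}{\cosh\tau+X}=\frac2\pi\,\frac{1+z^2}{1-z^2}\Big(\frac\pi2-2\arctan z\Big)\,.
\end{equation}
The second equality is the formula $\int_0^\infty(\cosh\tau+\cos\sigma)^{-1}d\tau=\sigma/\sin\sigma$. It shows that $\beta$ is also holomorphic in the unit disc. Since $\Re X>0$ for $\Re z>0$, we have $\Re\beta>0$ and $|\beta|\leq1$ there. Define
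\[
\varkappa(z)=\frac{1-\beta(z)}2\,,\qquad u(z)=\Re\int_0^z\varkappa(\zeta)\,\frac{d\zeta}\zeta\,.
\]
Then $u$ is harmonic in the right half-plane. In polar coordinates, $r\partial_ru=\Re\varkappa\leq\frac12$ and $\partial_\theta u=-\Im\varkappa$. Formula \eqref{beta} also gives the following facts:
\begin{itemize}
\item $\varkappa(z)=\frac2\pi z+O(z^2)$ near $0$, and $\varkappa(z)=\delta_*+O(|z-1|^2)$ near $1$;
\item $0\leq\varkappa\leq\delta_*$ on $[0,1]$;
\item $\Im\varkappa>0$ in the open first quadrant of the unit disc, because $\Im X>0$ there;
\item $\varkappa(e^{i\theta})$ is real for $|\theta|<\frac\pi2$ and tends to $\frac12$ as $\theta\to\frac\pi2$;
\item $\Re\varkappa(ir)=r^2/(1+r^2)$ for $-1<r<1$.
\end{itemize}
Thus $u(ir)=\frac12\log(1+r^2)$ for $|r|<1$, and $u$ is constant on the right half of the unit circle. As $u$ is Lipschitz in the half-disc $\Delta=\{|z|<1,\ \Re z>0\}$, this constant is $c$.

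Let $U$ be the continuous function on $\C$ determined by
\[
U=u\ \text{ on }\Delta\,,\qquad U(-z)=U(z)\,,\qquad U(1/z)=U(z)-\log|z|\,.
\]
Then $U=c$ on the unit circle and $U(ir)=\frac12\log(1+r^2)$ for all real $r$.

\begin{lem}\label{lem:U}
The function $U$ is an admissible potential with the following properties.
\begin{enumerate}
\item $U^\sharp=U-c$.
\item $U(z)\geq c+\frac12\log|z|$.
\item $U(re^{i\theta})$ is non-increasing in $\theta\in[0,\frac\pi2]$, strictly so if $0<r<1$.
\item $U(sz)\geq U(z)+\delta_*\log s$ for $-1\leq z\leq1$ and $0<s\leq1$.
\item $c+\log(1-s+sr)\leq U(r)$ for $r\geq0$ and $\frac25\leq s\leq\frac35$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $z\mapsto w$ preserves $\Delta$ and exchanges its two sides. The functions $U(z)-\log|1+z|$ and $U(w)-c$ are harmonic in $\Delta$ and agree on its boundary. Both are unchanged by $z\mapsto1/z$, and both decrease by $\log|w|$ under $z\mapsto-z$. This proves (1). Parts (2), (3) and (4) follow from the listed properties of $\varkappa$ and the symmetries of $U$.

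By (1) and (2), we also have $U(z)\geq\frac12\log|1-z^2|$, with equality on the imaginary axis. So at every point of the unit circle or of the imaginary axis, $U$ is touched from below by a harmonic function. Elsewhere $U$ is harmonic. Hence it is subharmonic, and it is admissible by (1) and (3).

By the symmetry $r\mapsto1/r$, it suffices to prove (5) for $r\leq1$ and $s=\frac25$. If $r\leq\frac14$, then $\sqrt2\,(3+2r)/5<1\leq e^{U(r)}$. If $\frac14\leq r\leq1$, then $(3+2r)/5\leq r^{\delta_*}$ by concavity, because $4^{-\delta_*}>0.7$. Now apply (4) with $z=1$.
\end{proof}

Set
\[
h(\alpha)=U^*(\alpha)=\inf_{r>0}\big(U(r)-c-\alpha\log r\big)\,.
\]
We have $U(r)\geq\max(0,\log r)$. This and Lemma \ref{lem:U}(4) give
\begin{equation}\label{h}
-c\leq h\leq0\,,\qquad h(0)=-c\,,\qquad h=0\ \text{ on }[\delta_*,1-\delta_*]\,.
\end{equation}
Being finite, concave and upper semicontinuous, $h$ is continuous on $[0,1]$.

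\subsection{The a priori estimates}

\begin{pro}\label{pro:apriori}
Suppose that $d\geq\delta_*n-o(n)$. Then, uniformly in $g\in\D(n,d)$ and $0\leq j\leq n$,
\[
M_j(g)\leq g(0)\,e^{-n(c+h(j/n))+o(n)}\,,\qquad M_j(\widehat g)\leq g(0)\,e^{-nh(j/n)+o(n)}\,.
\]
\end{pro}
\begin{proof}
We may assume that $g$ is radial and $g(0)=1$. Set
\[
E=\max_jM_j(g)\,e^{n(c+h(j/n))}\,,\qquad E'=\max_jM_j(\widehat g)\,e^{nh(j/n)}\,.
\]
Fix $0<s\leq1$ and let $T$ be attached to $z\mapsto U(sz)$. Then
\begin{equation}\label{Ts}
|T_j|\leq s^j\,e^{n(c+h(j/n))+o(n)}\,,\qquad T_j^\sharp\geq s^{\delta_*n}\,e^{nh(j/n)+o(n)}\,.
\end{equation}
The first inequality is Cauchy's estimate, combined with \eqref{BE1} and $U(z)\leq U(|z|)$. It is uniform in $j$ because, by Dini's theorem, the infimum defining $h$ is approximated uniformly in $\alpha$ by infima over compact sets of radii. The second inequality follows from \eqref{BE2} and Lemma \ref{lem:U}(4).

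For $s=1$, the identity $\inner g{\widehat T}=\inner{\widehat g}T$ reads
\[
2^{n/2}\sum_jM_j(g)\,T_j^\sharp=2^{-n/2}\sum_jM_j(\widehat g)\,T_j\,.
\]
By \eqref{Ts}, this gives $E\leq e^{o(n)}E'$. It remains to show that $E'\leq e^{o(n)}$.

Assume first that $d\geq(\delta_*+\epsilon)n$ for a fixed $\epsilon>0$, and take $s<1$. Since $M_j(g)=0$ for $0<j<d$, formulas \eqref{pairing} and \eqref{Ts} give
\[
s^{\delta_*n}E'\leq e^{o(n)}\big(1+s^dE\big)\leq e^{o(n)}\big(1+s^{(\delta_*+\epsilon)n}E'\big)\,.
\]
For large $n$ the last term is absorbed by the left-hand side. Hence $E'\leq s^{-\delta_*n}e^{o(n)}$ for every $s<1$, that is, $E'\leq e^{o(n)}$.

In general, apply this case to the restriction $g'$ of $g$ to $n'=\lfloor(1-\epsilon)n\rfloor$ coordinates. By \eqref{shortening},
\[
M_j(\widehat g)\leq2^{n-n'}M_{\min(j,n')}(\widehat{g'})\,.
\]
Since $h$ is uniformly continuous and $\epsilon>0$ is arbitrary, $E'\leq e^{o(n)}$ again.
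\end{proof}

For $j=0$ the second estimate says that $L_1(n,d)\leq2^{n/2+o(n)}$, which is the upper bound of \cite{Sal26a}.

\section{The constraint imposed by linearity}\label{sec:linearity}

For $0\leq s\leq1$ and $|z|=1$, consider the product function
\[
e_{s,z}(x)=(1-s)^{n-|x|}(s/z)^{|x|}\qquad(x\in\F_2^n)\,.
\]
Its absolute value is a probability distribution. The indicator of $C\times C$ has mean value $2^{-n}$ if $C$ has rate $\frac12$. The following lemma therefore expresses an exponential cancellation.

\begin{lem}\label{lem:linearity}
There is a constant $\rho\in(0,\frac1{10})$ with the following property. Let $J$ be a closed arc of the unit circle, contained in $\{0<|z-i|\leq\rho\}$, and let $\overline J$ be its complex conjugate. Then there is $b>0$ such that, for $d\geq n/6$ and every feasible $f$,
\[
\big|\inner f{e_{s,z}\otimes e_{s',z'}}\big|\leq4\cdot2^{-n}e^{-bn}
\]
whenever $s,s'\in[\frac12-\rho,\frac12+\rho]$ and $z,z'\in J\cup\overline J$.
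\end{lem}
\begin{proof}
Let $\tau=1/64$. The function $x\mapsto\tau^{|x|}$ has a non-negative Fourier transform. Hence, for $g\in\D(n,d)$ and any word $x_0$,
\begin{equation}\label{packing}
\sum_xg(x)\tau^{|x+x_0|}\leq\sum_xg(x)\tau^{|x|}\leq g(0)(1+2^n\tau^d)\leq2g(0)\,.
\end{equation}

Put $(p_0,p_1)=(1-s,s/z)$ and $(p_0',p_1')=(1-s',s'/z')$. For $k,l\in\F_2$, define
\[
a(k,l)=p_0p'_l+(-1)^kp_1p'_{1+l}\,,\qquad\mu_k=\max_l|a(k,l)|\,.
\]
The invariance $f(x,y)=f(x,x+y)$ and Parseval's identity in $x$ give
\begin{equation}\label{joint}
\begin{split}
\inner f{e_{s,z}\otimes e_{s',z'}}&=\sum_{x,y}f(x,y)\prod_{m=1}^np_{x_m}p'_{x_m+y_m}\\
&=2^{-n}\sum_{\xi,y}\fo_1f(\xi,y)\prod_{m=1}^na(\xi_m,y_m)\,.
\end{split}
\end{equation}
If $s=s'=\frac12$ and $z,z'\in\{\pm i\}$, then the matrix $\big(2|a(k,l)|\big)$ is a permutation matrix. By continuity, we can choose $\rho$ so that three things hold for all parameters within distance $\rho$ of these values:
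\[
\min_l|a(k,l)|\leq\tau\mu_k\,,\qquad|\mu_0-\mu_1|\leq\tau(\mu_0+\mu_1)\,,
\]
and the maxima $\mu_0$ and $\mu_1$ are attained at different values of $l$.

For each $\xi$ there is then a word $y_\xi$ such that
\[
\prod_m|a(\xi_m,y_m)|\leq\tau^{|y+y_\xi|}\prod_m\mu_{\xi_m}\,.
\]
By Lemma \ref{lem:slices}, we may apply \eqref{packing} first to $\fo_1f(\xi,\cdot)$ and then to $f(\cdot,0)$. So the absolute value of \eqref{joint} is at most
\begin{align*}
2\cdot2^{-n}\sum_\xi\fo_1f(\xi,0)\prod_m\mu_{\xi_m}
&=2\sum_xf(x,0)\Big(\frac{\mu_0+\mu_1}2\Big)^{n-|x|}\Big(\frac{\mu_0-\mu_1}2\Big)^{|x|}\\
&\leq4\Big(\frac{\mu_0+\mu_1}2\Big)^n.
\end{align*}
Finally, for one of the two choices of signs,
\[
\mu_0+\mu_1=|p_0p_0'\pm p_1p_1'|+|p_0p_1'\mp p_1p_0'|\leq(|p_0|+|p_1|)(|p_0'|+|p_1'|)=1\,.
\]
Equality requires $zz'=\pm1$ and $z/z'=\mp1$, hence $z^2=-1$. This is excluded on $J\cup\overline J$. By compactness, $\mu_0+\mu_1\leq e^{-b}$ for some $b>0$.
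\end{proof}

From now on we fix $\rho$. We also fix a non-degenerate arc $J$ as in the lemma, lying in the open first quadrant and so close to $i$ that
\begin{equation}\label{J}
\varkappa\geq\tfrac12-\tfrac\rho4\quad\text{on }J\,.
\end{equation}
This determines $b$.

\section{The test function}\label{sec:test}

We deform $U$ in three steps, which depend on a small parameter $t>0$. Write
\[
L=\log|z|\,,\qquad\varepsilon=120\,t^2\,,\qquad\gamma=t^{19/10}\,,\qquad\sigma=t^{27/10}\,.
\]
The positive constants $C,c_1,c_2,\dots$ do not depend on $t$. Regions will often be described in the coordinate $w$. In this coordinate, the point $z=1$ is the origin, the unit circle is the imaginary axis, and $\{|z|\geq1\}$ is the half-plane $\Re w\leq0$.

\subsection{Continuation across the unit circle}
The first step moves the Riesz measure of $U$ away from $z=1$.

\begin{lem}\label{lem:Ut}
For small $t$ there is a potential $U_t$ such that
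\begin{enumerate}
\item $U_t=U$ for $|z|\leq1$, and $U_t\leq c+(\frac12+\varepsilon)L$ for $|z|\geq1$;
\item $U_t\geq c+\frac12L$ for $|w|\geq\frac14$;
\item $U_t\leq c+\delta_*L+Ct^3$ for $|w|\leq t$, $\Re w\leq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G_r=\log|(r-w)/(r+w)|$ be the Green function of $\Re w<0$ with pole at $-r$. Then $L=G_1$ and
\[
\frac{2r|\Re w|}{|r-w|^2}\leq G_r\leq\frac{2r|\Re w|}{|r+w|^2}\qquad(\Re w\leq0)\,.
\]
Take $r=2t$. For small $t$, these bounds imply that $rG_r\leq30r^2L=\varepsilon L$ when $|w|\geq\frac14$, and that $rG_r\geq\frac25L$ when $|w|\leq t$. The function
\[
\Phi=c+(\tfrac12+\varepsilon)L-rG_r
\]
is subharmonic in $|z|>1$ and equals $c$ on the unit circle. Define
\[
U_t=\begin{cases}
U&\text{if }|z|\leq1\,,\\
\max(\Phi,u)&\text{if }|z|\geq1,\ |w|<\frac12\,,\\
\Phi&\text{if }|z|\geq1,\ |w|>\frac14\,.
\end{cases}
\]
The last two lines agree where they overlap, since $u\leq c+\frac12L\leq\Phi$ there. Properties (1) and (2) follow, using Lemma \ref{lem:U}(2) inside the disc. In the region of (3) we have $\Phi\leq c+\delta_*L$ and $u=c+(\delta_*+O(t^2))L$, which proves (3).

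It remains to check the sub-mean value inequality on the unit circle. At the points with $|w|<\frac12$, the harmonic function $u$ touches $U_t$ from below. At the other points $c+\frac12L$ does so, by (2).
\end{proof}

\subsection{Restoring admissibility}
Set
\[
\ell(z)=c+\log\Big|\frac{3+2z}5\Big|\,,\qquad\Psi_0=(1-\gamma)U_t+\gamma\ell\,.
\]
The zero of $3+2z$ gives $\Psi_0$ a logarithmic pole at $z=-\frac32$. It will be cut off at the end.

\begin{lem}\label{lem:Psi0}
For small $t$ we have $\Psi_0^\sharp(w)\leq\Psi_0^\sharp(|w|)$ for all $w$, and
\begin{equation}\label{gap}
\Psi_0^\sharp(w)\leq\Psi_0^\sharp(|w|)-c_1|w|\qquad\big(|w|\leq y,\ |\arg w|\geq\tfrac\pi{10}\big)\,.
\end{equation}
Here $y<1$ is any fixed number and $c_1$ depends only on $y$.
\end{lem}
\begin{proof}
Write $r=|w|$. We have $\ell^\sharp(w)=c+\log|(5+w)/10|$. If $\Re w\geq0$, then $U_t^\sharp(w)=U(w)-c$, and hence
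\[
\Psi_0^\sharp(r)-\Psi_0^\sharp(w)\geq\tfrac12\big(U(r)-U(w)\big)\,.
\]
If $\Re w\leq0$, then Lemma \ref{lem:Ut}(1) gives
\begin{align*}
U_t^\sharp(w)+c&\leq(\tfrac12-\varepsilon)\log|1-w^2|+2\varepsilon\log|1-w|\\
&\leq U(ir)+2\varepsilon\min(r,r^{-1})\,.
\end{align*}
In the same half-plane,
\[
\ell^\sharp(r)-\ell^\sharp(w)\geq\frac12\log\Big(1+\frac{10r}{25+r^2}\Big)\geq c_2\min(r,r^{-1})\,.
\]
As $\varepsilon=o(\gamma)$, we get $\Psi_0^\sharp(r)-\Psi_0^\sharp(w)\geq\frac12(U(r)-U(ir))$ there. Both claims now follow from Lemma \ref{lem:U}(3), because $U(w)=\frac2\pi\Re w+O(|w|^2)$ near $0$ in $\Delta$.
\end{proof}

\subsection{Lowering the potential along the contour}
On the unit circle $\Psi_0<c$, except at $z=1$. We want to lower $\Psi_0$ along a small detour around this point, without changing it on $[-1,1]$. The price is an increase on $J\cup\overline J$.

In the coordinate $w$ we have $J\cup\overline J=\{iy;\ y_0\leq|y|\leq y_3\}$, where $\frac12<y_0<y_3<1$. Choose $y_0<y_1<y_2<y_3$ and set
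\[
\Omega=\big\{0<|w|<y_2,\ |\arg w|>\tfrac\pi{10}\big\}\setminus\big\{|w|\leq y_1,\ \Re w\leq0\big\}\,.
\]
This is a simply connected domain shaped like a horseshoe. Its two ends are sectors of angle $\frac{2\pi}5$ with vertex $w=0$. It meets the imaginary axis in $I=\{iy;\ y_1<|y|<y_2\}$.

By Lemma \ref{lem:Ut}(2), the radial derivative of $U_t$ in the variable $z$ jumps by at least $\frac12-\varkappa=\frac12\beta$ across $I$. So the Riesz measure of $U_t$ dominates the measure $\nu=\frac1{4\pi}\beta(e^{i\theta})\,d\theta$ on $I$, which does not depend on $t$.

Let $\omega$ be the Green potential of $\nu$ in $\Omega$, extended by zero. It is continuous, because $\nu$ has a bounded density. It is positive in $\Omega$ and subharmonic off $I$. Near $w=0$ it is positive and harmonic in each of the two sectors and vanishes on their sides. Opening the sectors with the power $w^{5/2}$ and reflecting, we find that
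\begin{equation}\label{corner}
\omega\leq C|w|^{5/2}\quad\text{everywhere}\,,\qquad
\omega\geq c_3|w|^{5/2}\quad\text{if }|w|\leq y',\ \tfrac\pi5\leq|\arg w|\leq\tfrac{2\pi}5\,,
\end{equation}
where $y'=\frac12(y_1+y_2)$.

We now join the two ends of the horseshoe. Let $\omega_t$ be obtained from $\omega$ by replacing it, in the domain
\[
N_t=\big\{\tfrac t4<|w|<t,\ |\arg w|>\tfrac\pi{10}\big\}\,,
\]
with the harmonic function that has the same boundary values. Set
\[
S_t=\big\{\tfrac t2<|w|<y',\ |\arg w|>\tfrac{3\pi}{10}\big\}\,.
\]

\begin{lem}\label{lem:omega}
For small $t$, the function $\omega_t$ has the following properties.
\begin{enumerate}
\item $\Psi_0+A\omega_t$ is subharmonic for $0\leq A\leq\frac12$.
\item $0\leq\omega_t\leq C|w|$, and $\omega_t=0$ outside $\Omega\cup N_t$.
\item $\omega_t\geq c_4t^{5/2}$ on the boundary of $S_t$.
\end{enumerate}
\end{lem}
\begin{proof}
As a Poisson modification of $\omega$, the function $\omega_t$ is subharmonic off $I$ and satisfies $\omega_t\geq\omega$. Near $I$ its Riesz measure is $-\nu$, while that of $\Psi_0$ is at least $(1-\gamma)\nu$. This proves (1). By \eqref{corner} and the maximum principle, $\omega_t\leq Ct^{5/2}$ in $N_t$, which gives (2).

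The boundary of $S_t$ consists of two radial segments and two circular arcs. On the segments, (3) follows from \eqref{corner}. The outer arc is a compact subset of $\Omega$ independent of $t$. For the inner arc, consider the part of the boundary of $N_t$ where $|w|=t$ and $\frac\pi5\leq|\arg w|\leq\frac{2\pi}5$. There $\omega\geq c_3t^{5/2}$. By scale invariance, the harmonic measure of this part, seen from the inner arc, has a positive lower bound independent of $t$.
\end{proof}

Let $J_-$ and $J_+$ be paths with the same endpoints as $J$, each made of two short radial segments and an arc of a circle centred at $z=0$. We take $J_-$ in $|z|\leq1$ and $J_+$ in $|z|\geq1$. By \eqref{J}, we may fix them so close to $J$ that $\Re\varkappa\geq\frac12-\frac{3\rho}8$ between $J_-$ and $J$, and that $\ell\leq c-c_5$ on both paths. Set
\[
a=\min(b/4,\ \rho^2/4)\,.
\]

\begin{pro}\label{pro:Psi}
There exist an admissible potential $\Psi$, a number $\lambda>0$, and a contour $\Gamma$ in $|z|\geq1$ that contains $J\cup\overline J$ and winds once around $0$, such that
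\begin{enumerate}
\item $\Psi\leq U$ on $[-1,1]$, $\Psi(1)=c$ and $\Psi(0)\leq-\lambda$;
\item $\Psi\leq\frac35L+O(1)$ at infinity;
\item $\Psi\leq c+a$ on $J\cup\overline J$, and $\Psi\leq c-\lambda+\delta_*L$ on the rest of $\Gamma$;
\item $\Psi\leq c-\lambda+(\frac12\pm\frac\rho2)L$ on $J_\pm$.
\end{enumerate}
\end{pro}
\begin{proof}
We have $\omega\leq C|L|$ on $J_\pm$. Indeed, $\omega$ vanishes near the endpoint with $|w|=y_3$. Near the endpoint with $|w|=y_0$, it is harmonic on one side of the circle and zero on the circle and on the other side. Also, $\omega_t=\omega$ on $J_\pm$ for small $t$. So we can fix $A\in(0,\frac12]$, independent of $t$, such that
\begin{equation}\label{A}
A\omega_t\leq\min(a,\ c_1|w|)\quad\text{everywhere}\,,\qquad A\omega_t\leq\tfrac\rho{10}|L|\quad\text{on }J_\pm\,.
\end{equation}
Here $c_1$ is the constant in \eqref{gap} for $y=y_2$. Define
\[
\Psi_1=\begin{cases}
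\Psi_0+A\omega_t-\sigma&\text{in }S_t\,,\\
\max(\Psi_0+A\omega_t-\sigma,\ \Psi_0)&\text{outside }S_t\,,
\end{cases}
\]
and let $\Psi=\max(\Psi_1,-1)$.

Since $\sigma=o(t^{5/2})$, Lemma \ref{lem:omega}(3) shows that the two formulas for $\Psi_1$ agree near the boundary of $S_t$. Hence $\Psi_1$ is subharmonic and $\Psi$ is a potential. We have $\Psi_1\leq\Psi_0+A\omega_t$ everywhere, and $\Psi_1=\Psi_0$ on $[-1,1]$. The function $\omega_t$ is supported in the region where \eqref{gap} holds. Therefore Lemma \ref{lem:Psi0} and \eqref{A} give $\Psi_1^\sharp(w)\leq\Psi_1^\sharp(|w|)$. A constant function satisfies the same inequality, so $\Psi$ is admissible.

Let $\Gamma$ be the unit circle with the arc $|w|<t$ replaced by the semicircle $\{|w|=t,\ \Re w\leq0\}$. For small $t$ we have $\Psi_1>-1$, and so $\Psi=\Psi_1$, on $[-1,1]$, on $\Gamma$, on $J_\pm$ and near infinity.

Part (1) follows from Lemma \ref{lem:U}(5), since $\ell(1)=c$ and $\ell(0)<0=U(0)$. Part (2) follows from Lemma \ref{lem:Ut}(1).

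On the unit circle, $\Psi_0=c+\gamma(\ell-c)$, which is less than $c$ except at $z=1$. With \eqref{A} this gives (3) on $J\cup\overline J$. It also gives (3) on the remaining circular part of $\Gamma$, which is at positive distance from $z=1$ and on which $\omega_t=0$. The semicircle lies in $S_t$, and $\omega_t=0$ on it. There Lemma \ref{lem:Ut}(3) yields
\[
\Psi\leq c+\delta_*L+C(t^3+\gamma t)-\sigma\leq c+\delta_*L-\tfrac12\sigma\,.
\]

Finally, $U_t\leq c+(\frac12-\frac{3\rho}8)L$ on $J_-$ and $U_t\leq c+(\frac12+\varepsilon)L$ on $J_+$. For small $t$ it follows that
\[
\Psi_0\leq c-c_5\gamma+\big(\tfrac12\pm\tfrac\rho2\big)L-\tfrac\rho{10}|L|\quad\text{on }J_\pm\,,
\]
and (4) is a consequence of \eqref{A}. We fix a sufficiently small $t$, and then a sufficiently small $\lambda$.
\end{proof}

\subsection{The decomposition of the test function}

\begin{pro}\label{pro:T}
Let $T$ be attached to the potential $\Psi$ of Proposition \ref{pro:Psi}. Then $T_0^\sharp=2^{-n/2}e^{o(n)}$. Moreover, there are $\lambda'>0$ and a decomposition $T=K+N$ with the following properties.
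\begin{enumerate}
\item $K$ is an integral of the functions $e_{s,z}$ over $|s-\frac12|\leq\rho$ and $z\in J\cup\overline J$, against a complex measure of total variation at most $e^{n(c+a)+o(n)}$.
\item If $d\geq\delta_*n-o(n)$, then, uniformly in $g\in\D(n,d)$,
\[
\inner gT\leq e^{o(n)}g(0)\,,\qquad\inner g{|N|}\leq e^{-\lambda'n+o(n)}g(0)\,.
\]
\end{enumerate}
\end{pro}
\begin{proof}
By Proposition \ref{pro:Psi}(1), we have $\Psi^*\leq h$ and $\Psi^*(0)=\Psi^\sharp(0)=-c$. The value of $T_0^\sharp$ and the bound for $\inner gT$ therefore follow from \eqref{pairing}, \eqref{BE2} and Proposition \ref{pro:apriori}.

Cauchy's formula expresses $T_j$ as an integral over $\Gamma$. Denote the contribution of the two arcs by
\[
R_j=\frac1{2\pi i}\int_{J\cup\overline J}P_T(z)\,z^{-j-1}\,dz\,.
\]
Then \eqref{BE1} and Proposition \ref{pro:Psi} give
\begin{align}
|R_j|&\leq e^{n(c+a)+o(n)}&&\text{for all }j\,,\label{R1}\\
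|T_j-R_j|&\leq e^{n(c-\lambda)+o(n)}&&\text{for }j\geq d\,,\label{R2}\\
|R_j|&\leq e^{n(c-\lambda)+o(n)}&&\text{for }|\tfrac jn-\tfrac12|\geq\tfrac\rho2\,.\label{R3}
\end{align}
To get \eqref{R3}, shift $J$ to $J_-$ if $j<n/2$ and to $J_+$ if $j>n/2$, and shift $\overline J$ to the conjugate path.

Define
\[
K=\frac{n+1}{2\pi i}\int_{|s-\frac12|\leq\rho}\int_{J\cup\overline J}P_T(z)\,e_{s,z}\,\frac{dz}z\,ds\,,\qquad N=T-K\,.
\]
Then (1) holds, and $K_j=B_jR_j$, where
\[
B_j=(n+1)\binom nj\int_{|s-\frac12|\leq\rho}s^j(1-s)^{n-j}\,ds\,.
\]
The same integral over $[0,1]$ equals $1$. Since $\binom njs^j(1-s)^{n-j}\leq e^{-2n(s-j/n)^2}$, we have
\begin{equation}\label{B1}
0\leq1-B_j\leq(n+1)e^{-n\rho^2/2}\qquad\big(|\tfrac jn-\tfrac12|\leq\tfrac\rho2\big)\,.
\end{equation}
Also $\binom njs^j(1-s)^{n-j}\leq(1-s+sr)^nr^{-j}$ for all $r>0$. So Lemma \ref{lem:U}(5) gives
\begin{equation}\label{B2}
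0\leq B_j\leq(n+1)e^{nh(j/n)}\qquad(0\leq j\leq n)\,.
\end{equation}

Set $\lambda'=\min(\lambda,\rho^2/4)$. In view of Proposition \ref{pro:apriori}, it suffices to prove that
\begin{equation}\label{N}
|N_j|\leq e^{n(c+h(j/n)-\lambda')+o(n)}\qquad(j=0\text{ or }j\geq d)\,.
\end{equation}

Suppose that $d\leq j\leq(1-\delta_*)n$. Then $h(j/n)=o(1)$ by \eqref{h}, and
\[
N_j=(T_j-R_j)+(1-B_j)R_j\,.
\]
The first term is bounded by \eqref{R2}. The second is bounded by \eqref{R3} if $|\frac jn-\frac12|\geq\frac\rho2$, and by \eqref{R1} and \eqref{B1} otherwise.

Suppose now that $j=0$ or $j>(1-\delta_*)n$. Then $K_j$ satisfies the bound in \eqref{N}, by \eqref{R3} and \eqref{B2}. As $c+h\geq0$, it remains to see that $|T_j|\leq e^{-\lambda n+o(n)}$. For $j=0$ this holds because $\Psi(0)\leq-\lambda$. For $j>(1-\delta_*)n>\frac45n$, it follows from Proposition \ref{pro:Psi}(2) and Cauchy's estimate on a circle of large fixed radius.
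\end{proof}

\section{The exponential gap}\label{sec:gap}

\begin{thm}\label{thm:main}
There is a constant $\eta_0>0$ such that, for all sufficiently large $n$ and all $d\geq(\frac12-\frac1\pi-\eta_0)n$,
\[
L_2(n,d)\leq2^{(\frac12-\eta_0)n}\,.
\]
In particular, a binary linear code of length $n$ and minimum distance $d$ has rate at most $\frac12-\eta_0$ in this range.
\end{thm}
\begin{proof}
Suppose first that $d\geq\delta_*n-o(n)$. As $\delta_*>\frac16$, Lemma \ref{lem:linearity} applies for large $n$. Let $f$ be feasible, and let $T=K+N$ be as in Proposition \ref{pro:T}. Since $\widehat f$ and $\widehat T$ are non-negative, Parseval's identity gives
\begin{equation}\label{lower}
\inner f{T\otimes T}\geq\widehat f(0,0)\,(T_0^\sharp)^2=2^{-n}e^{o(n)}\sum_{x,y}f(x,y)\,.
\end{equation}
On the other hand, by the symmetry of $f$,
\[
\inner f{T\otimes T}=\inner f{K\otimes K}+2\inner f{T\otimes N}-\inner f{N\otimes N}\,.
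\]
We estimate the three terms. By Lemma \ref{lem:linearity} and Proposition \ref{pro:T}(1),
\[
|\inner f{K\otimes K}|\leq4\cdot2^{-n}e^{-bn}\,e^{2n(c+a)+o(n)}\leq e^{-bn/2+o(n)}\,.
\]
By Lemma \ref{lem:slices}, the function $G(y)=\inner{f(\cdot,y)}T$ belongs to $\D(n,d)$. Proposition \ref{pro:T}(2), applied to $G$ and then to $f(\cdot,0)$, shows that
\[
|\inner f{T\otimes N}|\leq\inner G{|N|}\leq e^{-\lambda'n+o(n)}\inner{f(\cdot,0)}T\leq e^{-\lambda'n+o(n)}\,.
\]
Applied to each $f(\cdot,y)$ and then to $f(0,\cdot)$, it shows that
\[
|\inner f{N\otimes N}|\leq e^{-\lambda'n+o(n)}\sum_yf(0,y)|N(y)|\leq e^{-2\lambda'n+o(n)}\,.
\]
Comparing with \eqref{lower}, we obtain
\begin{equation}\label{final}
L_2(n,d)^2\leq2^n\,e^{-\min(b/2,\lambda')n+o(n)}\,.
\end{equation}

If the theorem were false, there would be $n_k\to\infty$ and $d_k\geq(\delta_*-\frac1k)n_k$ such that $L_2(n_k,d_k)>2^{(\frac12-\frac1k)n_k}$. This contradicts \eqref{final}.
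\end{proof}

\begin{cor}\label{cor:gap}
The inequality \eqref{main} holds with $\eta=\eta_0/5$. Hence, on an open interval of relative distances containing $\frac12-\frac1\pi$, the exponent of $L_2$ is strictly smaller than that of $L_1$. So is the asymptotic rate of binary linear codes.
\end{cor}
\begin{proof}
Let $|d/n-\delta_*|\leq\eta$. Since $2\delta_*>\frac13$, Lemma \ref{lem:lower} below gives $L_1(n,d)\geq2^{(\frac12-3\eta)n}$ for large $n$. Theorem \ref{thm:main} gives $L_2(n,d)\leq2^{(\frac12-5\eta)n}$.
\end{proof}

\begin{rem}
The choice of the objective function matters. Loyfer and Linial consider both $\sum_{x,y}f(x,y)$ and $\sum_xf(x,0)$, and they report only minor numerical differences between the two. The second one, however, never improves on $L_1$ by more than a factor $3$ at level two. Indeed, if $g\in\D(n,d)$ and $g(0)=1$, then
\[
f(x,y)=\tfrac13\big(g(x)1_{y=0}+g(y)1_{x=0}+g(x)1_{x=y}\big)
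\]
is feasible, and $\sum_xf(x,0)\geq\frac13\sum_xg(x)$.
\end{rem}

\begin{rem}
We have not computed $\eta_0$, and the proof would give a very small value. The argument uses the constraint $\fo_1f\geq0$. It does not decide whether the weaker hierarchy of \cite{CJJ22} improves the exponent at a fixed level, nor what happens at relative distances far from $\delta_*$.
\end{rem}

\appendix

\section{Polynomials with positive coefficients}\label{app:positive}

We use the following result of Bergweiler and Eremenko, see \cite[Theorem 1 and Appendix]{BE15}. Let $v$ be subharmonic on $\C$, with $v(w)\leq\log|w|+O(1)$ at infinity and $v(\overline w)=v(w)\leq v(|w|)$. Then there are polynomials $q_k$ with positive coefficients, of degrees $d_k$, such that $d_k^{-1}\log|q_k|$ tends to $v$ in the sense of distributions, and locally uniformly on $(0,\infty)$.

\begin{proof}[Proof of Lemma \ref{lem:BE}]
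The function $v=\Psi^\sharp$ satisfies these hypotheses, and $v(w)=\log|w|+O(1)$ at infinity. On the positive axis, $v(r)$ is the maximum of $v$ on the circle of radius $r$. So it is a convex function of $\log r$, with slopes in $[0,1]$. Hence the function
\[
H(p_0,p_1)=|p_0|\,e^{v(p_1/p_0)}
\]
is non-decreasing in each variable when $p_0,p_1>0$, and it satisfies $H(p_0,p_1)\leq H(|p_0|,|p_1|)$. Let $\Psi_s(z)=\Psi(sz)$ and $\tau=(1-s)/(1+s)$. Then
\[
\Psi_s^\sharp(w)=\log H(1+\tau w,\ \tau+w)+\log\frac{1+s}2\,.
\]
This shows that $\Psi_s$ is admissible.

Set $P_k(z)=(1+z)^{d_k}q_k(w)$. By Hartogs' lemma,
\[
d_k^{-1}\log|P_k|\leq\Psi+o(1)\qquad(k\to\infty)
\]
uniformly on compact subsets of $\C\setminus\{-1\}$. The maximum principle and the continuity of $\Psi$ extend this to all compact subsets of $\C$. Moreover, $d_k^{-1}\log P_k\to\Psi$ locally uniformly on $(-1,1)$.

Replacing $P_k(z)$ by $P_k(sz)$ replaces $q_k(w)$ by a positive multiple of
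\[
(1+\tau w)^{d_k}\,q_k\Big(\frac{\tau+w}{1+\tau w}\Big)\,,
\]
which again has positive coefficients. We do this with $s=s_k$ tending to $1$ slowly enough. The upper bound is preserved, and the convergence becomes uniform on $[-1,1]$. Equivalently, $d_k^{-1}\log q_k-v\to0$ uniformly on $(0,\infty)$.

Fix $k$ and let $m=\lfloor n/d_k\rfloor$. Define $T$ by $P_T=P_k^m$, so that
\[
\sum_jT_j^\sharp w^j=q_k(w)^m\Big(\frac{1+w}2\Big)^{n-md_k}.
\]
In particular, $\widehat T\geq0$. As $n\to\infty$, we have, uniformly in $j$,
\[
\log T_j^\sharp=\inf_{r>0}\Big(\frac n{d_k}\log q_k(r)-j\log r\Big)+o(n)\,.
\]
Indeed, the upper bound holds by positivity of the coefficients. For the lower bound, keep one term of degree $j$ in the multinomial expansion, with exponents within $O(1)$ of the optimal real ones, and apply Stirling's formula. Letting $k=k(n)$ tend to infinity slowly enough, we obtain \eqref{BE1} and \eqref{BE2}.
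\end{proof}

\section{The lower bound for Delsarte's program}\label{app:lower}

The first part of the next lemma is the lower bound in Salmon's theorem \cite{Sal26a}. We include a proof for completeness.

\begin{lem}\label{lem:lower}
Let $d\leq\delta n$. If $\delta<\delta_*$, then $L_1(n,d)\geq2^{n/2}$ for large $n$. If $\delta\geq\delta_*$, then
\[
\log_2L_1(n,d)\geq\Big(1-\frac\delta{2\delta_*}\Big)n-o(n)\,.
\]
\end{lem}
\begin{proof}
By linear programming duality, $L_1(n,d)=2^n/\sum_jF_j$ for a radial function $F$ such that $F(0)=1$, $\widehat F\geq0$, and $F_j\leq0$ for $j\geq d$. Let $\Lambda=\sum_j|F_j|$. Since $\sum_jF_j>0$, we have
\begin{equation}\label{half}
\sum_{j<d}|F_j|>\frac\Lambda2\,.
\end{equation}

Let $\delta<\delta_*$ and suppose that $\Lambda\geq2^{n/2}$. On the unit circle, $|P_F|\leq\Lambda$. On the imaginary axis, $|P_F(z)|\leq|1+z|^n$, because the $F_j^\sharp$ are non-negative with sum $1$. The maximum principle in the two half-discs gives
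\[
|P_F(z)|\leq\Lambda\,e^{n(U(z)-c)}\qquad(|z|\leq1)\,.
\]
As $\varkappa(1)=\delta_*>\delta$, there is $r<1$ such that $U(r)-c-\delta\log r<0$. Cauchy's estimate on $|z|=r$ then shows that $\sum_{j<d}|F_j|=o(\Lambda)$, which contradicts \eqref{half} for large $n$. Hence $\sum_jF_j\leq\Lambda<2^{n/2}$, and the first claim follows.

Let $\delta\geq\delta_*$. Choose $\delta'<\delta_*$ and set $m=\lceil\delta n/\delta'\rceil$. By \eqref{shortening} and the first claim,
\[
L_1(n,d)\geq2^{n-m}L_1(m,d)\geq2^{n-m/2}
\]
for large $n$. Now let $\delta'$ tend to $\delta_*$.
\end{proof}

\end{document}
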